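\documentclass[12pt,a4paper,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cofib}{Cofib}
\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\sk}{sk}
\newcommand{\bC}{\mathbf C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\br}{\mathbf r}
\newcommand{\BC}{\mathbf{BornCoarse}}
\newcommand{\Orb}{\mathbf{Orb}}
\newcommand{\Fam}{\mathbf{Fam}}
\newcommand{\Fin}{\mathbf{Fin}}
\newcommand{\PSh}{\mathbf{PSh}}
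\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\fR}{\mathfrak R}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}

\title{Transfers and the injectivity of assembly maps for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a descent principle for equivariant coarse homology theories with transfers which can be iterated along families of subgroups. It implies that the assembly map for the family of finite subgroups is split injective for every linear group over a commutative ring, every subgroup of a virtually connected Lie group, and every elementary amenable group. Neither a finite-dimensional classifying space nor strong additivity of the theory is required. The result applies in particular to algebraic $K$-theory with coefficients.
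\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a group, let $\bC$ be a cocomplete stable $\infty$-category, and let $M\colon G\Orb\to\bC$ be a functor on the orbit category. For families of subgroups $\cF\subseteq\cD$ we have the relative assembly map
\begin{equation}\label{eq:ass}
\colim_{G_{\cF}\Orb}M\to\colim_{G_{\cD}\Orb}M\ .
\end{equation}
If $\cD$ consists of all subgroups, then its target is $M(*)$. We call a morphism split injective if it has a left inverse.

Bunke, Engel, Kasprowski and Winges introduced equivariant coarse homology theories with transfers in \cite{tr}, and they explained how transfers lead to split injectivity. Their descent principle \cite[Thm.~1.6 and Sec.~4.2]{tr} splits the assembly map of a Mackey functor for a finite group, provided that the classifying space $E_{\cF}G$ is compact. For finite groups the resulting theorem is optimal, see Remark~\ref{rem:finite}. Our goal is to remove the finiteness condition on the classifying space for a large class of infinite groups.

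Let $E\colon G\BC_{tr}\to\bC$ be an equivariant coarse homology theory with transfers.

\begin{ddd}\label{def:ME}
We define $M_E\colon G\Orb\to\bC$ by $M_E(T):=\colim_L E(L)$, where $L$ runs over the finite unions of $G$-orbits in $G_{can,min}\otimes T_{min,min}$.
\end{ddd}

If $E$ is continuous, then $M_E(T)\simeq E(G_{can,min}\otimes T_{min,max})$. If in addition $E$ is strongly additive and $\bC$ is compactly generated, then $M_E$ is a CP-functor in the sense of \cite[Def.~1.8]{desc}, and all CP-functors arise in this way.

The strongest general result known to us is \cite[Thm.~1.11]{desc}, which builds on \cite{CP,BR,RTY,Kas}. For a CP-functor it splits the assembly map for the family $\Fin$ of finite subgroups if $G$ has a version of finite decomposition complexity and $E_{\Fin}G$ has a finite-dimensional model. The same dimension hypothesis appears in the results on linear groups in \cite{Kas}, \cite[Sec.~2]{desc} and \cite[Sec.~1.1]{BCKW}. It excludes every group with a free abelian subgroup of infinite rank, for instance $SL_3(\Z[t])$. By contrast, the theorem of Guentner, Higson and Weinberger \cite{GHW} on the Baum--Connes assembly map covers all countable linear groups over a field.

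Our main result is the following theorem.

\begin{theorem}\label{thm:main}
Assume that $G$ is one of the following:
\begin{enumerate}
\item a subgroup of $GL_n(R)$ for a commutative ring $R$;
\item a subgroup of a virtually connected Lie group;
\item an elementary amenable group.
\end{enumerate}
Then for every equivariant coarse homology theory with transfers $E$ the assembly map
\[\colim_{G_{\Fin}\Orb}M_E\to M_E(*)\]
is split injective.
\end{theorem}

Algebraic $K$-theory with coefficients in an additive category or in a left-exact $\infty$-category with $G$-action is a CP-functor, and so is $A$-theory, see \cite[Thm.~1.4]{tr}, \cite[Ex.~1.10]{desc} and \cite{BCKW}. We obtain the integral $K$-theoretic Novikov conjecture for these groups.

\begin{kor}
For $G$ as in Theorem~\ref{thm:main}, the assembly map for $\Fin$ is split injective in each of these theories. In particular, if $G$ is torsion-free and $R$ is any ring, then $BG_+\wedge K(R)\to K(R[G])$ is split injective.
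\end{kor}

The theorem also applies to the theory of Bunke and Cisinski \cite{BCis} with values in noncommutative motives. That theory has transfers by \cite[Sec.~3.2]{tr}. It is remarked in the introduction of \cite{BCis} that the descent principle does not seem to apply to it, because it may fail to preserve products.

In Definition~\ref{def:red} we enlarge every subgroup-closed class of groups $\fX$ to a class $\overline{\fX}$. Let $\fR$ be the class obtained in this way from the finite groups. Let $\fF$ be the class of countable groups $H$ which have a finite-dimensional model for $E_{\Fin}H$ and for which the metric family $(K\backslash H)_{K\in\Fin}$ has finite decomposition complexity. The latter condition is called $H_{\Fin}$-FDC in \cite[Sec.~2]{desc}. Theorem~\ref{thm:main} follows from the next two results.

\begin{theorem}[Section~\ref{sec:red}]\label{thm:rel}
Let $\cD$ be a family of subgroups of $G$ containing $\Fin$. Assume one of the following:
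\begin{enumerate}
\item all members of $\cD$ belong to $\fR$;
\item all members of $\cD$ belong to $\overline{\fF}$, $E$ is strongly additive, and $\bC$ is compactly generated.
\end{enumerate}
Then $\colim_{G_{\Fin}\Orb}M_E\to\colim_{G_{\cD}\Orb}M_E$ is split injective.
\end{theorem}

\begin{theorem}[Sections~\ref{sec:perm}--\ref{sec:lin}]\label{thm:class}
The class $\fR$ is closed under subgroups, directed unions and extensions. It contains:
\begin{enumerate}
\item the groups listed in Theorem~\ref{thm:main};
\item the groups of finite asymptotic dimension which have a finite-dimensional model for $E_{\Fin}G$ and a bound on the orders of their finite subgroups;
\item the groups acting without inversions on a tree with vertex stabilizers in $\fR$.
\end{enumerate}
\end{theorem}

The class $\overline{\fF}$ contains $\fF$ and is closed under directed unions and actions on trees. So the second case of Theorem~\ref{thm:rel} contains and extends \cite[Thm.~1.11]{desc}.

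The proof does not produce a single splitting, but shows that a whole mapping spectrum vanishes. This stronger property can be inherited from the stabilizers of an action on a finite-dimensional complex, even if these stabilizers are infinite. For a linear group we apply this to one Bruhat--Tits building at a time, until only subgroups of $GL_m(\Z)$ remain. The buildings are not locally finite, and Proposition~\ref{prop:cat0} deals with this difficulty. The scheme is analogous to the permanence properties of the dual Dirac element in $KK$-theory \cite{EM}. The nilpotence argument which replaces the homotopy limit in the usual descent principle is a form of the ghost lemma, compare \cite{Chr,MNN}.

One would like to have Theorem~\ref{thm:main} for all groups with finite decomposition complexity. We do not prove this. In particular, we cannot treat a group of which we only know that it has finite asymptotic dimension. Some hypothesis on $G$ is to be expected, since topological coarse $K$-homology admits transfers \cite{BE} and a counterexample to Baum--Connes injectivity has been announced \cite{OAI}. We use neither of these results.

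\section{A descent principle}

In Section~\ref{sec:tf} we describe the structure which transfers induce on $M_E$. Section~\ref{sec:split} contains the descent principle, which only uses this structure. In Section~\ref{sec:constr} we construct the structure from $E$.

\subsection{Transfer functors}\label{sec:tf}

\begin{ddd}
The category $G\Fam$ of \emph{equivariant families of sets} is defined as follows:
\begin{enumerate}
\item An object $(T,P)$ consists of a $G$-set $T$, a family of sets $(P_t)_{t\in T}$, and a $G$-action on $\coprod_tP_t$ over $T$.
\item A morphism $(f,\phi)\colon(T,P)\to(T',P')$ consists of an equivariant map $f\colon T\to T'$ and an equivariant family of maps $\phi_t\colon P'_{f(t)}\to P_t$.
\end{enumerate}
\end{ddd}

For the trivial group this is the familiar category of containers, or polynomial functors. Coproducts are disjoint unions, and
\[(T,P)\otimes(T',P'):=\big(T\times T',(P_t\times P'_{t'})_{t,t'}\big)\]
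is a symmetric monoidal structure which distributes over them. For $G$-sets $T$ and $S$ we write $(T,S)$ for the constant family with fibre $S$. We abbreviate $T:=(T,*)$ and $[S]:=(*,S)$.

\begin{ddd}
A \emph{transfer functor} is a functor $N\colon G\Fam\to\bC$ which preserves small coproducts. We let $\cN_G$ denote the cocomplete stable $\infty$-category of transfer functors.
\end{ddd}

Mapping spectra in $\cN_G$ are formed in a sufficiently large universe. We will use three operations.
\begin{enumerate}
\item For a $G$-set $T$ we set $T\otimes N:=N(T\otimes-)$. Extension by colimits from the orbits defines $Y\otimes N$ for $Y$ in $\PSh(G\Orb)$. We have $Y\otimes(Y'\otimes N)\simeq(Y\times Y')\otimes N$.
\item For a $G$-set $S$ we set $N^S:=N([S]\otimes-)$. The morphism $*\to[S]$ induces the \emph{transfer} $N\to N^S$.
\item For a subgroup $H$ we set $\Res_HN:=N(G\times_H-)$ in $\cN_H$.
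\end{enumerate}
These operations preserve colimits, and the first two commute with each other. They commute with $\Res_H$ because $q\otimes(G\times_Hq')\cong G\times_H(q|_H\otimes q')$. Induction of families is left adjoint to restriction of families. Hence precomposition with restriction is left adjoint to $\Res_H$, and we get
\begin{equation}\label{eq:adj}
\map_{\cN_G}(G/H\otimes N,N')\simeq\map_{\cN_H}(\Res_HN,\Res_HN')\ .
\end{equation}

For a family of subgroups $\cF$ we set $\Gamma_{\cF}N:=E_{\cF}G\otimes N$ and define $\Lambda_{\cF}N$ by the cofibre sequence
\[\Gamma_{\cF}N\to N\to\Lambda_{\cF}N\ .\]
The value of $\Gamma_{\cF}N\to\Gamma_{\cD}N$ at $*$ is the relative assembly map \eqref{eq:ass} of $N|_{G\Orb}$. Recall that $E_{\cF}G$ is the realization of the simplicial $G$-set $T_{\cF}^{\bullet+1}$, where $T_{\cF}:=\coprod_{K\in\cF}G/K$.

\subsection{Split subgroups}\label{sec:split}

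Let $N$ be a transfer functor and $\cF$ be a family of subgroups. For $Y$ in $\PSh(G\Orb)$ we set
\[h(Y):=\map_{\cN_G}(Y\otimes\Lambda_{\cF}N,\Gamma_{\cF}N)\ .\]

\begin{ddd}
We let $\cS_{\cF}(N)$ be the set of subgroups $H$ of $G$ such that $h(G/K)\simeq0$ for all subgroups $K$ of $H$.
\end{ddd}

\begin{lem}\label{lem:split}\mbox{}
\begin{enumerate}
\item $\cS_{\cF}(N)$ is a family containing $\cF$. If $Y$ is a colimit of orbits with stabilizers in $\cS_{\cF}(N)$, then $h(Y)\simeq0$.
\item For every subgroup $H$ we have $\cS_{\cF|H}(\Res_HN)=\cS_{\cF}(N)|H$.
\item If $\cF\subseteq\cD\subseteq\cS_{\cF}(N)$, then $\Gamma_{\cF}N\to\Gamma_{\cD}N$ is split injective.
\end{enumerate}
\end{lem}

\begin{proof}
For $K$ in $\cF$ we have $G/K\otimes\Lambda_{\cF}N\simeq0$, and $h$ sends colimits to limits. This shows the first assertion. The second follows from \eqref{eq:adj}. For the third we apply $\Gamma_{\cD}$ to the defining sequence of $\Lambda_{\cF}N$ and get a cofibre sequence
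\[\Gamma_{\cF}N\to\Gamma_{\cD}N\to E_{\cD}G\otimes\Lambda_{\cF}N\ .\]
Its boundary map lies in $\pi_{-1}h(E_{\cD}G)=0$.
\end{proof}

Let $X$ be a simplicial $G$-set, $S$ be a $G$-set, and $\cD$ be a family of subgroups.

\begin{theorem}\label{thm:descent}
Assume:
\begin{enumerate}
\item $X$ is finite-dimensional and $|X^K|$ is contractible for every $K$ in $\cF$;
\item there is an equivariant map $X_0\to S$;
\item $\cD\subseteq\cS_{\cF}(N)$ and $\Lambda_{\cD}(N^S)\simeq0$.
\end{enumerate}
Then $G$ belongs to $\cS_{\cF}(N)$.
\end{theorem}

\begin{proof}
We define an exact endofunctor of $\cN_G$ by $IQ:=\Fib(Q\to Q^S)$. Let $\eta\colon I\to\mathrm{id}$ be the canonical transformation, and let $\eta^a\colon I^a\to\mathrm{id}$ be its iterates, so that $\eta^{a+b}_Q=\eta^b_Q\circ\eta^a_{I^bQ}$. Let $n$ be the dimension of $X$. We claim that $\eta^{n+1}$ vanishes on $|X|\otimes Q$ for every $Q$.

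Let $T$ be the set of non-degenerate $k$-simplices of $X$. It admits an equivariant map $\sigma$ to $S$. The morphism $T\to(T,S)$ in $G\Fam$ has a left inverse, given by the maps $*\to S$ with values $\sigma(t)$. Hence $T\otimes Q\to(T\otimes Q)^S$ is split injective, and $\eta$ vanishes on $T\otimes Q$.

Next let $Q'\to Q\to Q''$ be a cofibre sequence such that $\eta^a_{Q'}$ and $\eta^b_{Q''}$ vanish. Then $\eta^b_Q$ lifts to a morphism $I^bQ\to Q'$. By naturality, the composition of this lift with $\eta^a_{I^bQ}$ factors through $\eta^a_{Q'}$. So $\eta^{a+b}_Q$ vanishes. The claim now follows from the skeletal filtration of $X$.

The first assumption gives $|X|\times E_{\cF}G\simeq E_{\cF}G$. Therefore $\eta^{n+1}$ vanishes on $\Gamma_{\cF}N$ and on its shifts.

Let $Y$ be an orbit and set $Q:=\Lambda_{\cD}(Y\otimes\Lambda_{\cF}N)$. Lemma~\ref{lem:split} gives $h(E_{\cD}G\times Y)\simeq0$, so $h(Y)\simeq\map(Q,\Gamma_{\cF}N)$. Since
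\[Q^S\simeq Y\otimes\Lambda_{\cF}\Lambda_{\cD}(N^S)\simeq0\ ,\]
the morphism $\eta_Q$ is an equivalence, and hence so is $\eta^{n+1}_Q$. For every morphism $u\colon Q\to\Sigma^j\Gamma_{\cF}N$ we have
\[u\circ\eta^{n+1}_Q\simeq\eta^{n+1}_{\Sigma^j\Gamma_{\cF}N}\circ I^{n+1}u\simeq0\ .\]
Thus $u\simeq0$, and $h(Y)\simeq0$.
\end{proof}

By equivariant simplicial approximation, every finite-dimensional $G$-CW-complex is $G$-homotopy equivalent to a finite-dimensional simplicial $G$-set. We use this without further mention.

\begin{rem}\label{rem:finite}
Let $G$ be finite. The above arguments remain valid if we only allow families with finite fibres and finite $S$. A Mackey functor $M$ gives such a transfer functor: for finite $T$ we put $N(T,P):=M(\coprod_tP_t)$, and $(f,\phi)$ acts through the span $\coprod_tP_t\leftarrow\coprod_tP'_{f(t)}\to\coprod_{t'}P'_{t'}$. For $S=T_{\cF}$ the augmented simplicial set $T_{\cF}^{\bullet+1}\times S\to S$ is split, so $\Lambda_{\cF}(N^S)\simeq0$. If $E_{\cF}G$ is compact, then it is a retract of a finite complex, and a mapping telescope provides a finite-dimensional model. Theorem~\ref{thm:descent} with $\cD=\cF$ thus recovers the descent theorem of \cite[Sec.~4.2]{tr}.

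That theorem applies to all separating families, and it fails for every other family. Indeed, let $H$ be normal in $K$ with $K/H\cong C_p$, $H\in\cF$ and $K\notin\cF$. Consider the Mackey functor $M(T):=\mathbb F_p[T^H]^{hC_p}$. For $T$ in $G_{\cF}\Orb$ the group $C_p$ acts freely on $T^H$, so the norm identifies $M(T)$ with the homotopy orbits. Hence the domain of the assembly map is $C_*(BC_p;\mathbb F_p)$. It has non-trivial $\pi_1$, while $\pi_1M(*)=0$.
\end{rem}

\subsection{Transfer functors from coarse homology theories}\label{sec:constr}

We use the terminology of \cite{eq,tr}. By a \emph{locally finite space} we mean a $G$-bornological coarse space whose bounded subsets are the finite ones. Morphisms between such spaces are the equivariant, controlled, finite-to-one maps. They are all bornological. Every bounded coarse covering between locally finite spaces is a bounded covering \cite[Sec.~2.1]{tr}. The coarse structure of $G_{can,min}$ is generated by the entourages $U_F:=\{(g,g')\mid g^{-1}g'\in F\}$ for finite subsets $F$ of $G$.

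Let $\mathcal R$ be the category of triples $(T,P,B)$, where $(T,P)$ is in $G\Fam$ and $B$ is a finite subset of $T$. Its morphisms are the pairs $(f,\phi)$ with $f(B)\subseteq B'$. We consider the $G$-set
\[L(T,P,B):=\{(g,t,p)\mid g\in G,\ t\in gB,\ p\in P_t\}\]
with the diagonal action. We view it as a subspace of $G_{can,min}\otimes(\coprod_tP_t)_{min,min}$. Its coarse components are obtained by fixing $t$ and $p$.

Consider a chain of $n$ morphisms between objects $(T_i,P_i,B_i)$ of $\mathcal R$, and let $f_{ij}\colon T_i\to T_j$ be the composed maps. For $i\le j$ we set
\[X_{i,j}:=L(T_i,f_{ij}^*P_j,B_i)\ ,\qquad(f_{ij}^*P_j)_t:=(P_j)_{f_{ij}(t)}\ .\]
These spaces are related as follows.
\begin{enumerate}
\item Applying $\phi$ to the entry $p$ defines $X_{i,j}\to X_{i,j-1}$. This map preserves $g$ and $t$, so it is a bounded covering.
\item Applying $f$ to the entry $t$ defines $X_{i,j}\to X_{i+1,j}$. This map is controlled, and it is finite-to-one since $t\in gB_i$.
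\item The squares formed by these maps are cartesian squares of $G$-sets, and also of $G$-coarse spaces, because all maps preserve $g$. So they are admissible.
\end{enumerate}
Thus $(X_{i,j})$ is an $n$-simplex of $G\BC_{tr}$ as defined in \cite[Sec.~2.2]{tr}. The construction is compatible with faces and degeneracies and yields a functor $L\colon\mathcal R\to G\BC_{tr}$.

Let $E$ be an equivariant coarse homology theory with transfers.

\begin{ddd}
We define $M_E\colon G\Fam\to\bC$ as the left Kan extension of $E\circ L$ along the forgetful functor $\mathcal R\to G\Fam$.
\end{ddd}

The forgetful functor is a cocartesian fibration, so
\begin{equation}\label{eq:ME}
M_E(T,P)\simeq\colim_{B\subseteq T\text{ finite}}E(L(T,P,B))\ .
\end{equation}
In particular, this extends Definition~\ref{def:ME}.

Let $K$ be a subgroup and $Y$ be a locally finite $K$-space. We equip $G\times_KY$ with the minimal bornology and the entourages $G\times_KU$ for the invariant entourages $U$ of $Y$, and we set $E_K(Y):=E(G\times_KY)$. Induction preserves close maps, complementary pairs, flasque spaces and free unions, and it identifies the posets of invariant entourages. So $E_K$ satisfies the axioms of a coarse homology theory on locally finite $K$-spaces. It is strongly additive on them if $E$ is strongly additive. We write $L_K$ for the construction $L$ for the group $K$.

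\begin{lem}\label{lem:ME}
The functor $M_E$ is a transfer functor. For $K$-sets $T$ and $S$ we have an equivalence, natural in $T$,
\[\colim_{B\subseteq T\text{ finite}}E_K(L_K(T,S,B))\simeq(\Res_KM_E)(T,S)\ .\]
\end{lem}

\begin{proof}
If $T=\coprod_iT_i$, then $L(T,P,B)$ is the finite coarsely disjoint union of the spaces $L(T_i,P,B\cap T_i)$. By excision and \eqref{eq:ME}, $M_E$ preserves coproducts.

Let $T$ be transitive and $\emptyset\ne B\subseteq B'$. For $b$ in $B'$ choose $u_b$ in $G$ with $u_b^{-1}b\in B$, taking $u_b=e$ for $b$ in $B$. Then $(g,t,p)\mapsto(gu_{g^{-1}t},t,p)$ is an equivariant retraction of $L(T,P,B')$ onto $L(T,P,B)$ which is close to the identity. So in this case the colimit \eqref{eq:ME} is computed by any non-empty $B$. The same holds for $E_K$ and $L_K$.

For $B\subseteq T\subseteq G\times_KT$ we have $G\times_KL_K(T,S,B)\cong L(G\times_K(T,S),B)$. This gives a natural map from the left-hand side of the asserted equivalence to the right-hand side. Both sides preserve coproducts in $T$, and for transitive $T$ both are computed by a one-point set $B$.
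\end{proof}

\section{Vanishing results}\label{sec:van}

In this section we verify the condition $\Lambda_{\cD}(M_E^S)\simeq0$ of Theorem~\ref{thm:descent} in two situations. Except in Corollary~\ref{kor:van}, we only use that $E$ satisfies the four axioms of a coarse homology theory on locally finite spaces. We fix a family $\cD$ and write $T:=T_{\cD}$.

\subsection{The obstruction to \v{C}ech descent}

Let $Y$ be a locally finite space. A \emph{labelling} of $Y$ is an invariant subset $A$ of $Y\times T$ whose fibres $A_y\subseteq T$ are finite. For $k\ge-1$ we consider the subspaces
\[A^{[k]}:=\{(y,t_0,\dots,t_k)\mid t_i\in A_y\}\subseteq Y\otimes(T^{k+1})_{min,min}\ .\]
They form an augmented simplicial object with $A^{[-1]}=Y$. We set
\[O(Y,A):=\Cofib\big(|E(A^{[\bullet]})|\to E(Y)\big)\ .\]
This is functorial for morphisms $f\colon Y\to Y'$ with $A_y\subseteq A'_{f(y)}$. Invariant subsets are given the induced coarse structure and labelling unless we say otherwise.

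\begin{lem}\label{lem:O}\mbox{}
\begin{enumerate}
\item $O(-,A)$ is excisive for equivariant complementary pairs.
\item If the coarse structure of $Y$ is a directed union of $G$-coarse structures, then $O(Y,A)$ is the colimit of the values for these structures.
\item If $\lambda\colon Y\to T$ is equivariant, constant on coarse components, and satisfies $\lambda(y)\in A_y$ for all $y$, then $O(Y,A)\simeq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Complementary pairs and directed unions of coarse structures pull back along $A^{[k]}\to Y$. So the first two assertions follow from excision and $u$-continuity of $E$. For the third, the maps $(y,t_0,\dots,t_k)\mapsto(y,\lambda(y),t_0,\dots,t_k)$ are morphisms. They split the augmented simplicial object, and we apply \cite[Lem.~6.1.3.16]{HTT}.
\end{proof}

All spaces below have a coordinate $g$ in $G$. For a finite subset $B$ of $T$ we let $A_B$ be the labelling with fibres $gB$, and we put
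\[O(Y):=\colim_BO(Y,A_B)\ .\]
For $Y=G_{can,min}\otimes S_{min,min}$ we have $A_B^{[k]}=L(T^{k+1},S,B^{k+1})$. The sets $B^{k+1}$ are cofinal among the finite subsets of $T^{k+1}$. If $E$ has transfers, we therefore get
\begin{equation}\label{eq:obs}
\Lambda_{\cD}(M_E^S)(*)\simeq O(G_{can,min}\otimes S_{min,min})\ .
\end{equation}

We will also consider spaces $Z$ with a further invariant coordinate $n$ in $\N$, called the \emph{level}. For a sequence $\bB=(B_n)$ of finite subsets of $T$ we let $A_{\bB}$ be the labelling with fibres $gB_n$. We write $Z_{\le m}$ for the subspace of points of level at most $m$ and set
\[\bar O(Z,\bB):=\Cofib\big(\colim_mO(Z_{\le m},A_{\bB})\to O(Z,A_{\bB})\big)\ .\]
The first two assertions of Lemma~\ref{lem:O} carry over to $\bar O$. By excision, $\bar O$ does not change if we remove an invariant union of coarse components which meets only finitely many levels.

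\subsection{Finite relative dimension}

Let $S$ be a $G$-set and $F$ be a subset of $G$. A map $\tau$ from a subset $S'$ of $S$ to a $G$-set is called \emph{$F$-equivariant} if $\tau(gs)=g\tau(s)$ whenever $g\in F$ and $s,gs\in S'$.

\begin{ddd}\label{def:dim}
The $G$-set $S$ has \emph{finite dimension relative to $\cD$} if there is $d$ in $\N$ such that for every finite subset $F$ of $G$ there exist:
\begin{enumerate}
\item a cover $S=S_0\cup\dots\cup S_d$;
\item $F$-equivariant maps $\tau_i$ with finite image from $S_i$ to a $G$-set with stabilizers in $\cD$.
\end{enumerate}
\end{ddd}

This is a relative form of dynamic asymptotic dimension \cite{GWY}, and a variant of finite $\cD$-amenability \cite{Bar}, for the action on $\beta S$. The condition passes to every $G$-set which maps equivariantly to $S$. It is preserved by restriction along a homomorphism $\phi\colon H\to G$ if $\cD$ is replaced by $\{K\le H\mid\phi(K)\in\cD\}$. The maps $\tau_i$ can always be taken with values in $T$.

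The use of a flasque ray in the next proof is inspired by Wright's argument \cite{Wri}.

\begin{theorem}\label{thm:van}
If $S$ has finite dimension relative to $\cD$, then $O(G_{can,min}\otimes S_{min,min})\simeq0$.
\end{theorem}

\begin{proof}
Let $F$ be a finite symmetric subset of $G$ containing $e$. Let $X$ be $G\times S$ with the coarse structure generated by $U_F\times\mathrm{diag}_S$. By Lemma~\ref{lem:O} it suffices to show $O(X)\simeq0$.

For every $k$ in $\N$ choose $S^k_i$ and $\tau^k_i\colon S^k_i\to T$ as in Definition~\ref{def:dim} for the set $F^k$. Let $C_k$ be the union of the images of the $\tau_i^k$. Consider the increasing sequences $\bB$ with $F^nC_k\subseteq B_n$ for all $k\le n$. They form a directed poset, and their terms are cofinal among the finite subsets of $T$. So it suffices to show
\begin{equation}\label{eq:goal}
\colim_mO(X,A_{B_m})\simeq0
\end{equation}
for each such sequence. We fix $\bB$ and omit it from the notation $\bar O$.

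Let $Z$ be $\N\times G\times S$ with the coarse structure whose entourages are the subsets of the sets
\[V_r:=\{((n,g,s),(n',g',s))\mid|n-n'|\le r,\ g^{-1}g'\in F^r\}\ .\]
Since $\bB$ is increasing, the shift $n\mapsto n+1$ exhibits every $A_{\bB}^{[k]}$ as a flasque space. Hence $O(Z,A_{\bB})\simeq0$. The projection $Z_{\le m}\to X$ induces a coarse equivalence from the part of $A_{\bB}^{[k]}$ over $Z_{\le m}$ to $A_{B_m}^{[k]}$, whose inverse is the inclusion of the level $m$. These projections are compatible as $m$ varies. Therefore \eqref{eq:goal} is equivalent to $\bar O(Z)\simeq0$.

Call an invariant subset $W$ of $Z$ \emph{negligible} if $\bar O(Y)\simeq0$ for every $r$ and every invariant subset $Y$ of $V_r[W]$. The union of negligible subsets $W$ and $W'$ is negligible. To see this, apply excision to the complementary pair $(Y\cap V_r[W],(Y\cap V_j[W'])_j)$ on $Y\subseteq V_r[W\cup W']$.

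Set $J_k:=\{n\mid k^2\le n<(k+1)^2\}$. For $i\le d$ and $\delta\in\{0,1\}$ we consider
\[W:=\bigcup_{k\equiv\delta\ (2)}\{(n,g,s)\mid n\in J_k,\ g^{-1}s\in S^k_i\}\ ,\qquad\lambda(n,g,s):=g\,\tau^k_i(g^{-1}s)\ .\]
These $2(d+1)$ invariant subsets cover $Z$, and $\lambda\colon W\to T$ is equivariant. It remains to show that $W$ is negligible.

Let $Y$ be an invariant subset of $V_r[W]$. By Lemma~\ref{lem:O} it suffices to show for every $j\ge1$ that $\bar O$ vanishes on $Y$ with the structure generated by $V_j\cap(Y\times Y)$. Put $l:=2r+j$ and choose $k_0\ge l$ with $k_0\not\equiv\delta$. Let $W^+$ be the part of $W$ over the intervals $J_k$ with $k>k_0$, and let $W^-$ be the rest. For $k\ge k_0$ the interval $J_k$ has more than $l$ elements. So if two points of $W$ are $V_l$-close and one lies in $W^+$, then both lie over the same $J_k$. Since $\tau_i^k$ is $F^l$-equivariant, $\lambda$ takes the same value on them.

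It follows that $Y$ is the coarsely disjoint union of the subsets $Y^\pm:=Y\cap V_r[W^\pm]$. The part $Y^-$ meets only finitely many levels. For $y$ in $Y^+$ we define $\lambda(y):=\lambda(w)$, where $w$ is any point of $W^+$ which is $V_r$-close to $y$. This map is well-defined, equivariant and constant on coarse components. If $y=(n,g,s)$ and $w$ lies over $J_k$, then $r\le k\le k^2-r\le n$. Consequently $\lambda(y)\in gF^rC_k\subseteq gB_n$. By Lemma~\ref{lem:O}, $O(-,A_{\bB})$ vanishes on $Y^+$ and on all its invariant subsets. Hence $\bar O(Y)\simeq0$.
\end{proof}

\subsection{Finite decomposition complexity}

This section is only needed for the second case of Theorem~\ref{thm:rel}. It adapts the strategy of \cite{RTY,fdc} to the functor $O$.

We recall the definition from \cite{GTY12,GTY13}. A family of metric spaces $\cY$ is \emph{$r$-decomposable} over a family $\cY'$ if every member of $\cY$ is a union of two subspaces, each of which is a union of members of $\cY'$ at mutual distances greater than $r$. The families with finite decomposition complexity form the smallest class which contains the uniformly bounded families, and which contains $\cY$ whenever for every $r$ the family $\cY$ is $r$-decomposable over some family in the class. This property passes to subspaces, so $\fF$ is closed under subgroups.

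\begin{theorem}\label{thm:fdc}
Assume:
\begin{enumerate}
\item $\bC$ is compactly generated and $E$ is strongly additive;
\item $G$ belongs to $\fF$ and $\cD=\Fin$;
\item $S$ has finite stabilizers.
\end{enumerate}
Then $O(G_{can,min}\otimes S_{min,min})\simeq0$.
\end{theorem}

\begin{proof}
By mapping out of compact objects we can assume that $E$ takes values in spectra. Choose a proper integer-valued length function on $G$, and let $F_r$ be its ball of radius $r$. We equip $S$ with the distance $d(s,s'):=\inf\{r\mid s'\in F_rs\}$. The orbits of $S$ are isometric to spaces $K\backslash G$ with $K$ finite, so they form a family with finite decomposition complexity.

For a family $\cY=(Y_j)_{j\in J}$ of subsets of $S$ we consider the subspace
\[X(\cY):=\{(j,g,s)\mid g^{-1}s\in Y_j\}\subseteq J_{min,min}\otimes G_{can,min}\otimes S_{min,min}\ .\]
Let $U_r$ be its entourage induced by $U_{F_r}$, and write $O(\cY):=O(X(\cY))$. We call $\cY$ \emph{null} if $O(\cY')\simeq0$ whenever, for some $r$, every member of $\cY'$ lies in the $r$-neighbourhood of a member of $\cY$. We show by induction that all families with finite decomposition complexity are null. The theorem is the case of the family of orbits.

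\emph{Bounded families.} Suppose that the members of $\cY$ have diameter at most $D$. We give $X(\cY)$ the structure generated by $U_r$. Let $\{j\}\times C\times\{s\}$ be the coarse component of a point $(j,e,s)$. Every element of $C$ has the form $kb$ with $k\in G_s$ and $b\in F_D$. If $kb$ and $k'b'$ are $U_{F_r}$-close, then $k^{-1}k'\in F_{2D+r}$. Hence
\[C\subseteq\langle G_s\cap F_{2D+r}\rangle F_D\ .\]
Only finitely many finite subgroups are generated by subsets of $F_{2D+r}$. So only finitely many sets $C$ occur, and all are finite. The $G$-set of non-empty finite subsets of $G$ maps equivariantly to $T$. Sending a point to the image of the projection of its component to $G$, we obtain a map $\lambda$ as in Lemma~\ref{lem:O} for all sufficiently large $A_B$. Passing to the colimit over $r$ gives $O(\cY)\simeq0$. As uniform boundedness is inherited by neighbourhoods and subsets, $\cY$ is null.

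\emph{Products.} For a sequence of families $(\cY_n)$ let $Z(\cY_\bullet)$ be the free union of the spaces $X(\cY_n)$. We now write $\bar O:=\colim_{\bB}\bar O(-,\bB)$, where $\bB$ runs over all sequences. We claim that
\begin{equation}\label{eq:prod}
\bar O(Z(\cY_\bullet))\simeq\Cofib\Big(\bigoplus_nO(\cY_n)\to\prod_nO(\cY_n)\Big)\ .
\end{equation}
Let $C_n$ be the simplicial spectrum $\colim_BE(A_B^{[\bullet]})$ formed over $X(\cY_n)$. Strong additivity gives $\colim_{\bB}E(A_{\bB}^{[k]})\simeq\prod_nC_{n,k}$, as one checks on homotopy groups. The same holds for the augmentations. So we must show $|\prod_nC_n|\simeq\prod_n|C_n|$.

The construction of $C_{n,k}$ from $T^{k+1}$ extends to a coproduct preserving functor on all $G$-sets, as in Lemma~\ref{lem:ME}. Hence the homology of the simplicial abelian group $\pi_qC_n$ is a Bredon homology of $E_{\Fin}G$. It vanishes above the dimension $m$ of a model, and the same then holds for $\pi_q\prod_nC_n$. For any simplicial spectrum $C$ with this vanishing property, the spectral sequence of the skeletal filtration shows that $\pi_*|C|$ is the image of $\pi_*\sk_mC\to\pi_*\sk_{m+1}C$. Skeleta commute with products, and \eqref{eq:prod} follows.

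\emph{The induction step.} Suppose that for every $r$ the family $\cY$ is $r$-decomposable over a null family. This property is inherited by the families $\cY'$ in the definition of a null family, so it suffices to show $O(\cY)\simeq0$. By \eqref{eq:prod} it suffices to show $\bar O(Z)\simeq0$, where $Z$ is the free union for the constant sequence $\cY$.

For a sequence of natural numbers $\br=(r_n)$, the subscript $\br$ will indicate the coarse structure on a union whose entourages are the subsets of the sets $V_l:=\coprod_nU_{lr_n}$. Since $\bar O(Z)\simeq\colim_{\br}\bar O(Z_{\br})$, it is enough to show that every map $\bar O(Z_{\br})\to\bar O(Z)$ is zero.

For each $n$ choose a $3nr_n$-decomposition $Y_j=Y^0_{j,n}\cup Y^1_{j,n}$ of the members of $\cY$ over a null family. Let $\cW^i_n$ be the family of the $nr_n$-neighbourhoods in $Y_j$ of the pieces of $Y^i_{j,n}$, for all $j$. Let $\cW^{01}_n$ be the family of intersections of members of $\cW^0_n$ and $\cW^1_n$ belonging to the same $j$. We get a commuting square
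\begin{equation}\label{eq:sq}
\begin{array}{ccc}
Z(\cW^{01}_\bullet)_{\br}&\to&Z(\cW^1_\bullet)_{\br}\\
\downarrow&&\downarrow\\
Z(\cW^0_\bullet)_{\br}&\to&Z_{\br}
\end{array}
\end{equation}
of injective maps. We claim that $\bar O$ sends it to a push-out.

Let $W^0\cap W^1$, $W^0$ and $W^1$ be the images of the three other corners in $Z_{\br}$. Distinct members of one of our families belonging to the same $j$ have distance greater than $nr_n$. So on the levels $n\ge l$ the entourage $V_l$ of each corner agrees with that of its image. Different levels are coarsely disjoint. Writing each coarse structure as the union of the structures generated by the $V_l$, we see that the corners and their images have the same $\bar O$.

Let $Y^1\subseteq Z$ be the subset defined by the sets $Y^1_{j,n}$. We have the complementary pair $(W^0,(V_l[Y^1])_l)$ on $Z_{\br}$, and its intersection with $W^1$. The set $V_l[Y^1]$ lies in $W^1$ on the levels $n\ge l$. Hence excision identifies the cofibres of $\bar O(W^0\cap W^1)\to\bar O(W^1)$ and $\bar O(W^0)\to\bar O(Z_{\br})$. This proves the claim.

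The square \eqref{eq:sq} maps to the corresponding square of free unions. By \eqref{eq:prod}, $\bar O$ vanishes on the three corners of the latter other than $Z$. So $\bar O(Z_{\br})\to\bar O(Z)$ factors through a push-out of zero objects.
\end{proof}

Let $E$ be an equivariant coarse homology theory with transfers. Let $H$ be a subgroup of $G$, $\cD$ be a family of subgroups of $H$, and $S$ be an $H$-set.

\begin{kor}\label{kor:van}
Assume one of the following:
\begin{enumerate}
\item $S$ has finite dimension relative to $\cD$;
\item the hypotheses of Theorem~\ref{thm:fdc} hold with $H$ in place of $G$.
\end{enumerate}
Then $\Lambda_{\cD}((\Res_HM_E)^S)\simeq0$ in $\cN_H$.
\end{kor}

\begin{proof}
Every object of $H\Fam$ is a coproduct of objects $H\times_K[P]$ for subgroups $K$ of $H$ and $K$-sets $P$. The value on such an object is $\Lambda_{\cD|K}((\Res_KM_E)^{S\times P})(*)$. By Lemma~\ref{lem:ME} and the computation leading to \eqref{eq:obs}, this is $O(K_{can,min}\otimes(S\times P)_{min,min})$, formed with $E_K$ and $\cD|K$. Either assumption is inherited by $K$ and $S\times P$. So we can apply Theorem~\ref{thm:van} or Theorem~\ref{thm:fdc}.
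\end{proof}

\section{Application: linear groups}

We now combine the descent principle with the vanishing results and prove Theorem~\ref{thm:rel}. The rest of the section is geometric and proves Theorem~\ref{thm:class}.

\subsection{Reducible groups}\label{sec:red}

Let $\fX$ be a non-empty class of groups which is closed under isomorphisms and subgroups.

\begin{ddd}\label{def:red}
A group $G$ is \emph{reducible to $\fX$} if there is a finite-dimensional simplicial $G$-set $X$ such that:
\begin{enumerate}
\item $|X^K|$ is contractible for every finite subgroup $K$;
\item $X_0$ has finite dimension relative to the family of subgroups belonging to $\fX$.
\end{enumerate}
We set $\fX_0:=\fX$. For an ordinal $\alpha>0$ we let $\fX_\alpha$ be the class of groups reducible to $\bigcup_{\beta<\alpha}\fX_\beta$. Finally, $\overline{\fX}$ is the union of all $\fX_\alpha$.
\end{ddd}

Every $\fX_\alpha$ is closed under subgroups. A group reducible to $\overline{\fX}$ belongs to $\overline{\fX}$, since its subgroups form a set. Recall that $\fR=\overline{\fX}$ for the class $\fX$ of finite groups. We write $\fR_\alpha$ for the corresponding classes $\fX_\alpha$.

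\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Set $\cS:=\cS_{\Fin}(M_E)$. By Lemma~\ref{lem:split} it suffices to show $\cD\subseteq\cS$.

The family $\cS$ contains the finite subgroups. In the second case it also contains every subgroup $H$ in $\fF$. This follows from Theorem~\ref{thm:descent} for $\Res_HM_E$ and Corollary~\ref{kor:van}, where $X$ is a finite-dimensional model for $E_{\Fin}H$, $S=X_0$, and both families are $\Fin$.

Now let $H$ be a subgroup which is reducible to a class $\fX$, and suppose that all subgroups of $H$ in $\fX$ lie in $\cS$. We apply Theorem~\ref{thm:descent} and Corollary~\ref{kor:van} to the family of these subgroups, with $X$ as in Definition~\ref{def:red} and $S=X_0$. This gives $H\in\cS$. Transfinite induction finishes the proof.
\end{proof}

\subsection{Permanence properties}\label{sec:perm}

\begin{lem}\label{lem:fib}\mbox{}
\begin{enumerate}
\item A directed union of groups in $\fX$ is reducible to $\fX$.
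\item Let $\phi\colon H\to G$ be a homomorphism. If $G$ and the preimages of all finite subgroups of $G$ belong to $\fR$, then so does $H$.
\end{enumerate}
\end{lem}

\begin{proof}
For the first assertion take $X=*$. Given $F$, choose a subgroup $K$ in $\fX$ containing $F$, and map the point to the coset $K$ in $G/K$.

For the second we use induction on $\alpha$ with $G\in\fR_\alpha$. The case $\alpha=0$ is clear. Otherwise let $H$ act through $\phi$ on a simplicial set $X$ which exhibits $G\in\fR_\alpha$. The fixed sets of finite subgroups of $H$ are contractible. Moreover, $X_0$ has finite dimension relative to the family of subgroups $K$ with $\phi(K)\in\bigcup_{\beta<\alpha}\fR_\beta$. These subgroups belong to $\fR$ by induction.
\end{proof}

We next recall the standard passage between covers and partitions of unity. For a $G$-set $T$ let $\Prob_\nu(T)$ be the set of probability measures on $T$ supported on at most $\nu$ points. Let $\mu_1\ge\mu_2\ge\dots$ be the masses of such a measure $\mu$, continued by zeros. Since $\sum_kk(\mu_k-\mu_{k+1})=1$, the invariant sets
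\[\Prob_{\nu,k}(T):=\{\mu\mid\mu_k-\mu_{k+1}\ge\nu^{-2}\}\ ,\qquad1\le k\le\nu\ ,\]
cover $\Prob_\nu(T)$. For $\mu$ in $\Prob_{\nu,k}(T)$ let $\sigma_k(\mu)$ be the set of its $k$ heaviest points. The map $\sigma_k$ is equivariant, and for $\mu,\mu'$ in $\Prob_{\nu,k}(T)$ we have
\begin{equation}\label{eq:top}
\|\mu-\mu'\|_\infty<\tfrac12\nu^{-2}\quad\Longrightarrow\quad\sigma_k(\mu)=\sigma_k(\mu')\ .
\end{equation}

We say that a $G$-set $S$ \emph{has measures relative to $\cD$} if there is $\nu$ with the following property. For every finite subset $F$ of $G$ and every $\epsilon>0$ there are a $G$-set $T$ with stabilizers in $\cD$ and a map $\mu\colon S\to\Prob_\nu(T)$ such that:
\begin{enumerate}
\item all $\mu(s)$ are supported in one finite subset of $T$;
\item $\|\mu(gs)-g\mu(s)\|_1\le\epsilon$ for all $g$ in $F$ and $s$ in $S$.
\end{enumerate}

\begin{lem}\label{lem:meas}
If $S$ has finite dimension relative to $\cD$, then it has measures relative to $\cD$. If $S$ has measures relative to $\cD$, then it has finite dimension relative to the family of groups with a finite index subgroup in $\cD$.
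\end{lem}

\begin{proof}
Assume that $F$ is symmetric and contains $e$, and choose $S_i$ and $\tau_i$ for $F^{2m}$. Let $w_i(s)$ be the number of integers $0\le l<m$ such that $F^ls$ meets $S_i$. If $w_i(s)>0$, put $t_i(s):=g^{-1}\tau_i(gs)$ for any $g$ in $F^m$ with $gs\in S_i$. This does not depend on $g$. For $f$ in $F$ we have $|w_i(fs)-w_i(s)|\le1$, and $t_i(fs)=ft_i(s)$ if both weights are positive. The measure $\sum_iw_i(s)\delta_{t_i(s)}$ has mass at least $m$. Its normalization has the required properties with $\nu=d+1$ and $\epsilon=2(d+1)/m$.

Conversely, take $\epsilon<\frac12\nu^{-2}$. By \eqref{eq:top} the maps $\sigma_k\circ\mu$ on the sets $\mu^{-1}(\Prob_{\nu,k}(T))$ are $F$-equivariant. They have finite image in the $G$-set of non-empty finite subsets of $T$.
\end{proof}

The next proof uses finite wreath products in the way that is customary for the Farrell--Jones conjecture, compare \cite{BLRR}.

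\begin{prop}\label{prop:ext}
The class $\fR$ is closed under extensions.
\end{prop}

\begin{proof}
Let $\fR^w\subseteq\fR$ be the class of groups $G$ such that $G\wr Q=G^Q\rtimes Q$ belongs to $\fR$ for every finite group $Q$. It contains the finite groups and is closed under subgroups.

It is also closed under extensions. Let $K$ be normal in $H$ with $K$ and $H/K$ in $\fR^w$. Under $H\wr Q\to(H/K)\wr Q$ the preimage of a finite subgroup $Q'$ is an extension with kernel $K^Q$ and quotient $Q'$. It embeds into $K^Q\wr Q'\le K\wr(Q\times Q')$, so it lies in $\fR$. Lemma~\ref{lem:fib} gives $H\wr Q\in\fR$. In particular, $\fR^w$ is closed under finite products and finite index overgroups.

It remains to show that a group $G$ which is reducible to $\fR^w$ belongs to $\fR^w$, since then $\fR=\fR^w$ by induction. Let $X$ be as in Definition~\ref{def:red}. The group $G\wr Q$ acts on the finite-dimensional simplicial set $X^{\times Q}$. The fixed set of a finite subgroup $K$ is a product, indexed by the $K$-orbits in $Q$, of fixed sets of finite subgroups of $G$ in $X$. So it is contractible.

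By Lemma~\ref{lem:meas} we have maps $\mu\colon X_0\to\Prob_\nu(T)$ for $G$-sets $T$ with stabilizers in $\fR^w$. Product measures give maps
\[X_0^{\times Q}\to\Prob_{\nu^{|Q|}}(T^{\times Q})\ .\]
They are equivariant up to $|Q|\epsilon$ for all elements of $G\wr Q$ with entries in $F$. The stabilizers of $T^{\times Q}$ are virtually finite products of groups in $\fR^w$, and hence lie in $\fR^w$. By Lemma~\ref{lem:meas}, $G\wr Q$ is reducible to $\fR^w$, so it belongs to $\fR$.
\end{proof}

\begin{prop}\label{prop:asdim}
Assume:
\begin{enumerate}
\item $G$ has finite asymptotic dimension;
\item the finite subgroups of $G$ have order at most $m$;
\item $E_{\Fin}G$ has a finite-dimensional model.
\end{enumerate}
Then $G$ belongs to $\fR$.
\end{prop}

\begin{proof}
Let $d$ be the asymptotic dimension. Given a finite symmetric set $F$, we can cover $G$ by sets $Y_0,\dots,Y_d$ whose $U_F$-connected components $C$ satisfy $C^{-1}C\subseteq B$ for one finite set $B$. Choose a point $x_C$ in each $C$. Define $\tau_i\colon Y_i^{-1}\to G$ by $\tau_i(s):=sx_C$, where $s^{-1}\in C$. This map is $F$-equivariant with image in $B$. So Lemma~\ref{lem:meas} provides maps $\mu\colon G\to\Prob_{d+1}(T)$, where $T$ is a free $G$-set.

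For a finite subgroup $K$ we define $G/K\to\Prob_{m(d+1)}(T)$ by $sK\mapsto|K|^{-1}\sum_{k\in K}\mu(sk)$. The support and the error are bounded as for $\mu$, independently of $K$. By Lemma~\ref{lem:meas}, every $G$-set with finite stabilizers has finite dimension relative to $\Fin$. We apply this to the vertices of a finite-dimensional model for $E_{\Fin}G$.
\end{proof}

\begin{kor}\label{kor:ea}
The groups $GL_m(\Z)$ and all elementary amenable groups belong to $\fR$.
\end{kor}

\begin{proof}
The group $GL_m(\Z)$ has finite asymptotic dimension \cite{Ji}, and its finite subgroups have bounded order by Minkowski's theorem. The space of positive definite matrices is a finite-dimensional model for its classifying space for $\Fin$ \cite[Sec.~4]{Lue}. So $GL_m(\Z)\in\fR$, and in particular $\Z\in\fR$. By Lemma~\ref{lem:fib} and Proposition~\ref{prop:ext}, all abelian groups lie in $\fR$. The elementary amenable groups are generated from the finite and the abelian groups by extensions and directed unions \cite[Sec.~2]{Chou}.
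\end{proof}

\subsection{Trees and buildings}

Let $X$ be a piecewise Euclidean simplicial complex with finitely many isometry types of simplices, and assume that it is CAT(0). Let $G$ act on $X$ by simplicial isometries. We do not assume that $X$ is locally finite. The following proposition allows us to replace finite images by bounded images in Definition~\ref{def:dim}.

\begin{prop}\label{prop:cat0}
Let $S$ be a $G$-set and $\cD$ be a family of subgroups. Assume:
\begin{enumerate}
\item $\cD$ contains the stabilizers of all simplices of $X$;
\item there is $d$ such that for every finite subset $F$ of $G$ there are a cover $S=S_0\cup\dots\cup S_d$ and $F$-equivariant maps $c_i\colon S_i\to X$ with bounded image.
\end{enumerate}
Then $S$ has finite dimension relative to $\cD$.
\end{prop}

\begin{proof}
Assume that $F$ is symmetric and contains $e$. Choose $o$ in $X$ and $R$ such that the images of the $c_i$ lie in the $R$-ball around $o$. We first construct, for every $\epsilon>0$, a map $\psi\colon X\to X$ with finite image such that
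\begin{equation}\label{eq:psi}
d(\psi(gx),g\psi(x))\le\epsilon\qquad\text{for }g\in F\text{ and }d(x,o)\le R\ .
\end{equation}

Put $C_0:=\{o\}$, and let $C_{k+1}$ be the finite set of midpoints of pairs of points in $FC_k$. Note that $FC_k\subseteq C_{k+1}$. For every $x$ choose a point $p_k(x)$ in $C_k$ nearest to $x$. Fix $x$ and $g$ as in \eqref{eq:psi} and set
\[\rho_k:=d(x,C_k)^2\ ,\qquad a_k:=p_k(x)\ ,\qquad b_k:=g^{-1}p_k(gx)\ .\]
Since $C_k$ contains $C_{k-1}$ and $gC_{k-1}$, both $d(x,a_k)^2$ and $d(x,b_k)^2$ are at most $\rho_{k-1}$. The midpoint of $a_k$ and $b_k$ lies in $C_{k+1}$. The CN-inequality of Bruhat and Tits \cite[Ch.~II.1]{BH} therefore gives
\[\rho_{k+1}\le\rho_{k-1}-\tfrac14d(a_k,b_k)^2\ .\]
Summing over $k$ we get $\sum_{k=1}^md(a_k,b_k)^2\le8R^2$.

Let $m$ be a power of two, and let $\psi(x)$ be obtained from $p_1(x),\dots,p_m(x)$ by repeatedly taking midpoints of consecutive pairs. Then $\psi$ has finite image. Convexity of the metric yields
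\[d(\psi(x),g^{-1}\psi(gx))\le\frac1m\sum_{k=1}^md(a_k,b_k)\le\sqrt{8R^2/m}\ .\]
So \eqref{eq:psi} holds for large $m$.

Barycentric coordinates identify $X$ with a subset of $\Prob_\nu(V)$, where $V$ is the set of vertices and $\nu=\dim X+1$. They are uniformly Lipschitz, since there are only finitely many shapes of simplices. For small $\epsilon$, it follows from \eqref{eq:psi} and \eqref{eq:top} that $\sigma_k\circ\psi\circ c_i$ is $F$-equivariant on the set
\[S_{i,k}:=\{s\in S_i\mid\psi(c_i(s))\in\Prob_{\nu,k}(V)\}\ .\]
Its image is a finite set of simplices of $X$. The $(d+1)\nu$ sets $S_{i,k}$ cover $S$.
\end{proof}

Fixed sets of finite groups in $X$ are non-empty and convex \cite[Ch.~II.2]{BH}. Hence the barycentric subdivision of $X$, viewed as the nerve of the poset of simplices, satisfies the first condition of Definition~\ref{def:red}. Its vertices are the simplices of $X$.

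\begin{kor}\label{kor:tree}
If $G$ acts without inversions on a tree with vertex stabilizers in $\fX$, then $G$ is reducible to $\fX$.
\end{kor}

\begin{proof}
The set of simplices maps equivariantly to the set $S$ of vertices, so it suffices to apply Proposition~\ref{prop:cat0} to $S$. Fix a vertex $o$ and an integer $r\ge1$ with $d(o,go)\le r$ for all $g$ in $F$. Put $j(s):=\lfloor d(s,o)/r\rfloor$ and divide $S$ into $S_0$ and $S_1$ by the parity of $j$. Let $c(s)$ be the vertex on the geodesic $[s,o]$ at distance $\max(j(s)-1,0)r$ from $s$. Then $d(c(s),o)\le2r$.

Let $g$ be in $F$ and $s,gs\in S_i$. Since $d(gs,o)$ and $d(gs,go)=d(s,o)$ differ by at most $r$, we have $j(gs)=j(s)$. The geodesics $[gs,o]$ and $[gs,go]$ share an initial segment of length at least $j(s)r-r/2$. Hence $c(gs)=gc(s)$.
\end{proof}

Let $\K$ be a field with a discrete valuation $v$, valuation ring $\fo$ and uniformizer $\varpi$. A subgroup of $SL_n(\K)$ is called \emph{$v$-bounded} if $v$ is bounded below on the entries of its elements. The next proof is an equivariant variant of the fact that buildings have finite asymptotic dimension \cite{DS}.

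\begin{prop}\label{prop:bt}
Let $G$ be a subgroup of $SL_n(\K)$. If all $v$-bounded subgroups of $G$ belong to $\fX$, then $G$ is reducible to $\fX$.
\end{prop}

\begin{proof}
Let $X$ be the Bruhat--Tits building of $SL_n(\K)$. It is a CAT(0) complex as above, and its vertices are the homothety classes of $\fo$-lattices in $\K^n$ \cite[Sec.~6.9 and~11.2]{AB}. Every vertex has a unique representative $\gamma\fo^n$ with $0\le v(\det\gamma)<n$, and this number is different for the different vertices of a simplex. Choosing the least one gives an equivariant map from the set of simplices to the set $S$ of all lattices. In particular, stabilizers of simplices are $v$-bounded. It suffices to verify the second assumption of Proposition~\ref{prop:cat0} for $S$.

We call lattices $x,x'$ \emph{$r$-close} if $\varpi^rx\subseteq x'\subseteq\varpi^{-r}x$. For lattices $s$ and $x$ there is a basis $(e_i)$ of $s$ such that $x=\bigoplus_i\fo\varpi^{a_i}e_i$ with $a_1\le\dots\le a_n$. The number of indices with $a_i\le b$ is the dimension of the image of $x\cap\varpi^bs$ in $\varpi^bs/\varpi^{b+1}s$. This shows that $a(s,x):=(a_i)$ is well-defined, and that $\|a(s,x)-a(s,x')\|_\infty\le r$ if $x$ and $x'$ are $r$-close.

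For a function $f\colon\Z\to\Z$ with $f(b+1)-f(b)\in\{0,1\}$ for all $b$ we define
\[f_s(x):=\sum_{b\in\Z}\varpi^{f(b)-b}(x\cap\varpi^bs)=\bigoplus_i\fo\varpi^{f(a_i)}e_i\ .\]
The equality holds because the minimum of $f(b)-b+\max(a_i,b)$ over all $b$ is $f(a_i)$. The first expression shows that $f_{gs}(gx)=gf_s(x)$.

Put $o:=\fo^n$, and choose $r\ge1$ such that $go$ is $r$-close to $o$ for all $g$ in $F$. Let $z(s,x):=(\lfloor a_i/r\rfloor)_i$ in $\Z^n$. For $z$ in $\Z^n$ let $f^z$ be the function as above with $f^z(0)=0$ for which $f^z(b+1)=f^z(b)$ exactly if $b$ lies in $\bigcup_i[z_ir,(z_i+2)r)$. Then $|f^z(b)-b|\le2nr$, so $f^z_s(x)$ is $2nr$-close to $x$.

We claim that $f^z_s(x)=f^z_s(x')$ if $x,x'$ are $r$-close and $z(s,x)=z(s,x')=z$. With $e_i$ and $a_i$ as above for $x$, we have $\varpi^{a_i+r}e_i\in x'\cap\varpi^{a_i+r}s$. Hence $\varpi^{f^z(a_i+r)}e_i\in f^z_s(x')$. Since $f^z(a_i+r)=f^z(a_i)$, we get $f^z_s(x)\subseteq f^z_s(x')$. The claim follows by symmetry.

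We divide $S$ into $2^n$ parts according to the class of $z(s,o)$ modulo two, and we set
\[c(s):=f^{z(s,o)}_s(o)\ .\]
These lattices are $2nr$-close to $o$, so their classes form a bounded subset of $X$. Let $g$ be in $F$ and suppose that $s$ and $gs$ lie in the same part. The entries of $z(gs,o)$ and $z(gs,go)=z(s,o)$ differ by at most one, so these vectors are equal to the same $z$. By the claim,
\[c(gs)=f^z_{gs}(o)=f^z_{gs}(go)=gc(s)\ .\qedhere\]
\end{proof}

\subsection{Linear groups}\label{sec:lin}

The use of finitely many valuations in the following proof goes back to \cite{AS}, see also \cite{GHW,GTY12}.

\begin{theorem}\label{thm:lin}
For every commutative ring $R$, every subgroup $G$ of $GL_n(R)$ belongs to $\fR$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fib} we can assume that $G$ and $R$ are finitely generated. The nilradical of $R$ is then nilpotent and is an intersection of finitely many prime ideals. So $G$ maps with nilpotent kernel to a finite product of general linear groups over finitely generated fields. By Proposition~\ref{prop:ext} and Corollary~\ref{kor:ea} we can assume that $G$ is a finitely generated linear group over one such field.

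This field is finite over a purely transcendental extension of its prime field. We restrict scalars and add the inverse of the determinant as a diagonal entry. After changing $n$ we have
\[G\le SL_n(R_0[1/f])\ ,\qquad R_0=\Z[t_1,\dots,t_r]\ \text{ or }\ R_0=\mathbb F_p[t_1,\dots,t_r]\ ,\]
for some $r\ge1$ and some non-zero $f$ in $R_0$. Let $v_1,\dots,v_l$ be the following discrete valuations on the fraction field of $R_0$: the negative of the total degree, and the valuations belonging to the prime factors of $f$.

Let $c\ge0$ be an integer, and suppose that $a$ in $R_0[1/f]$ satisfies $v_i(a)\ge-c$ for all $i$. Then $f^ca$ lies in $R_0$ and has degree at most $c\deg f+c$. So these elements $a$ lie in a finitely generated abelian group.

We show by induction on $j$ that every subgroup $H$ of $G$ which is $v_i$-bounded for all $i>j$ belongs to $\fR$. For $j=0$, the additive span of $H$ in $M_n(R_0[1/f])$ is a finitely generated abelian group by the previous paragraph. The group $H$ acts faithfully on it by left multiplication. Thus $H$ is finite in positive characteristic, and it embeds into some $GL_m(\Z)$ in characteristic zero. In both cases $H\in\fR$.

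For $j>0$, all $v_j$-bounded subgroups of $H$ lie in $\fR$ by induction. Proposition~\ref{prop:bt} gives $H\in\fR$. The case $j=l$ is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
The closure properties were shown in Section~\ref{sec:red}, Lemma~\ref{lem:fib} and Proposition~\ref{prop:ext}. Linear and elementary amenable groups are covered by Theorem~\ref{thm:lin} and Corollary~\ref{kor:ea}. The kernel of the adjoint representation of a virtually connected Lie group meets the identity component in its centre, and so it is virtually abelian. Hence the subgroups of such a Lie group belong to $\fR$ by Proposition~\ref{prop:ext}. The last two items follow from Proposition~\ref{prop:asdim} and Corollary~\ref{kor:tree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:class} all subgroups of $G$ belong to $\fR$. We apply Theorem~\ref{thm:rel} to the family of all subgroups.
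\end{proof}

\end{document}
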